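\documentclass[12pt]{amsart}
\usepackage[hmargin=2.5cm,vmargin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[linktocpage=true]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\HH}{\mathrm{H}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\gr}{\operatorname{gr}}
\newcommand{\id}{\operatorname{id}}
\newcommand{\hi}{\mathrm{hi}}

\begin{document}

\title[The free $p$-rank of products of odd spheres]{The free $p$-rank of products of odd spheres\\ via weighted $E_\infty$ models}
\author{Claude}
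\date{Autonomous unpublished manuscript}

\begin{abstract}
The rank conjecture predicts that $(\Z/p)^r$ can act freely on a product of $k$ spheres only if $r\leq k$. It is known for $p=2$, and for primes larger than three times the dimension of the product. We prove it for products of $k$ odd-dimensional spheres at all primes $p>4k^2+2k$, with no condition on the dimensions or on the action on homology. More precisely, we show that for any $(\Z/p)^r$-space whose mod~$p$ cohomology is an exterior algebra on $k$ odd generators, the polynomial classes of the group which vanish in equivariant cohomology form an ideal of height at most $k$. The proof puts the $E_\infty$ structure of the equivariant cochains into a $\GL_k$-equivariant normal form, and controls the Steenrod operations by a weight filtration. We also discuss what prevents the method from reaching small primes and even-dimensional spheres.
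\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

A product of $k$ odd-dimensional spheres carries an evident free action of $(\Z/p)^k$, with one cyclic group rotating each factor. For tori, rational homotopy theory shows rather quickly that one cannot do better. For finite groups the question has been open since the 1950s, one reason being that mod~$p$ cochains have no commutative model. In this paper, we show that the failure of commutativity is harmless once $p$ exceeds a quadratic function of the number of spheres.

\subsection{Question and known results}
The \emph{rank conjecture} states that a free action of $(\Z/p)^r$ on $S^{n_1}\times\dots\times S^{n_k}$ forces $r\leq k$; see Benson--Carlson \cite{BC} for its place in the theory of finite group actions. The case $k=1$ is due to Smith \cite{Smith}, and the case $k=2$ to Conner \cite{Conner} and Heller \cite{Heller}.

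For general $k$ and odd $p$, the known results restrict the dimensions of the spheres. Spheres of equal dimension were treated by Carlsson \cite{Carlsson} and Browder \cite{Browder} for homologically trivial actions, and by Adem and Browder \cite{AB} in general. Okutan and Yal\c{c}\i n \cite{OY} dealt with homologically trivial actions on spheres whose dimensions are large compared to their differences. The work closest to ours is that of Hanke \cite{Hanke}. Using tame homotopy theory, he adapted the rational argument of Allday and Halperin \cite{AH} and proved the conjecture for
\[
p>3(n_1+\dots+n_k).
\]

The prime $2$ was recently settled by VandeBogert \cite{VdB}, who proved that the total mod~$2$ Betti number of a finite free $(\Z/2)^r$-complex is at least $2^r$. The odd-primary analogue announced there, in joint work with Walker, gives $p^r\leq 2^{k(p-1)}$ for a product of $k$ spheres. This does not yield $r\leq k$, and it becomes weaker as $p$ grows. In particular, even for fixed $k$, these results leave infinitely many primes open.

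\subsection{The general setup}
Let $p$ be an odd prime, $\F=\F_p$ and $G=(\Z/p)^r$. Cohomology is taken with coefficients in $\F$, and we write
\[
R=\HH^*(G)=\F[x_1,\dots,x_r]\otimes\Lambda(t_1,\dots,t_r),\qquad |x_i|=2,\quad |t_i|=1.
\]
We consider $G$-spaces $X$ such that
\begin{equation}\label{eq:exterior}
\HH^*(X)=\Lambda(y_1,\dots,y_k),\qquad |y_i|\text{ odd},\quad k\geq1,
\end{equation}
and we study the ideal
\[
I_X=\ker\bigl(\F[x_1,\dots,x_r]\to \HH^*_G(X)\bigr).
\]
For a free action on a finite-dimensional complex, $I_X$ has height $r$. If all the $y_i$ were transgressive, one would compare the equivariant cochains with a Koszul complex on $k$ elements and expect Krull's theorem to bound the height by $k$. In general they are not transgressive, and there are three things to do:
\begin{itemize}
\item[a)] replace the equivariant cochains by a model on $R\otimes\HH^*(X)$,
\item[b)] extract from this model $k$ polynomials in $r$ variables, and
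\item[c)] show that $I_X$ vanishes at each of their common zeros.
\end{itemize}

\subsection{Main results}

\begin{theorem}\label{thm:height}
Let $X$ be a $G$-space satisfying \eqref{eq:exterior}. If $p>2k(2k+1)$, then $I_X$ has height at most $k$.
\end{theorem}

Nothing is assumed here about the degrees $|y_i|$, the fundamental group of $X$, or the action of $G$ on $\HH^*(X)$.

\begin{theorem}\label{thm:rank}
Let $p>2k(2k+1)$, and let $X$ be a finite-dimensional $G$-CW complex satisfying \eqref{eq:exterior}. Then some point of $X$ has an isotropy group of rank at least $r-k$. Moreover, if $(\Z/p)^r$ acts freely and continuously on
\[
S^{n_1}\times\dots\times S^{n_k},\qquad n_1,\dots,n_k\text{ odd},
\]
then $r\leq k$.
\end{theorem}

The last inequality is sharp. The same bound holds for free actions on any closed manifold satisfying \eqref{eq:exterior}, such as a compact connected Lie group of rank $k$, or a complex or quaternionic Stiefel manifold of $k$-frames.

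We do not prove the rank conjecture in full. Odd primes $p\leq 2k(2k+1)$ and products with even-dimensional factors are not covered. Hanke's theorem allows even-dimensional factors, and its bound is smaller than ours when the spheres have low dimension. For products of odd spheres, Theorem~\ref{thm:rank} leaves only the primes below $4k^2+2k$, however large the dimensions are.

The proof has four steps:
\begin{itemize}
\item[(I)] in Proposition~\ref{prop:model} we transfer the $E_\infty$ structure of the equivariant cochains to $R\otimes\HH^*(X)$,
\item[(II)] in Proposition~\ref{prop:split} we show that the complex governing such structures has a $\GL_k$-equivariant contraction below an explicit line,
\item[(III)] in Proposition~\ref{prop:normal} we use this contraction to normalize the structure, which produces the $k$ polynomials,
\item[(IV)] and in Proposition~\ref{prop:weights} we construct, at each common zero, positive weights which the differential has to increase.
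\end{itemize}

\subsection{Structure of the paper}
Section~\ref{sec:general} describes the method and recalls the operadic language. The model is built in Section~\ref{sec:model}. Section~\ref{sec:bar} is pure algebra and contains the vanishing line and the equivariant contraction. The normal form is obtained in Section~\ref{sec:normal}, and Section~\ref{sec:weights} constructs the weights and completes the proofs. In Section~\ref{sec:discussion} we comment on the remaining cases.

\section{General method and notations}\label{sec:general}

\subsection{Comparison with the rational argument}
For a torus action, the Borel construction has a Sullivan model $\mathbb{Q}[x]\otimes\Lambda(y)$. Let $f_i(x)$ be the part of $dy_i$ not involving the $y$'s. Since $d$ is a derivation, evaluation at a common zero of the $f_i$ kills all boundaries. This is the idea behind the Allday--Halperin inequality \cite{AH}.

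In characteristic $p$ the differential of a small model need not be a derivation. It is corrected by higher operations, and these cannot be removed. For example, the $p$-fold Massey product of $t_i$ is $\pm x_i$, which does not vanish at the points we are interested in. However, operations that cannot be removed have at least $p$ inputs, and their homological degree is about as large as their number of inputs. Giving each input a weight slightly smaller than its nominal one therefore makes all such operations negligible at once.

The suitable weights depend on the point, and so does the basis of the span of the $y_i$ to which they are attached. The equations defining the point must be chosen before either is known. This is the reason for insisting on $\GL_k$-equivariance.

\subsection{$E_\infty$ structures as Maurer--Cartan elements}
Let $\E$ be the Barratt--Eccles operad over $\F$, without nullary operations. We recall from \cite{BF} that $\E(1)=\F$, that $\E(j)$ is a free resolution of the trivial $\Sigma_j$-module, that $\E$ acts naturally on normalized cochains, and that a tensor product of $\E$-algebras is an $\E$-algebra. Algebras over $\E$ are regarded as non-unital, even when they have a unit.

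Let $\T$ be the operadic bar construction of $\E$, with differential $d_\T$. It is spanned by rooted trees whose vertices have at least two inputs and are labelled by elements of $\E$. The \emph{bar degree} $s$ of a tree is its number of vertices plus the homological degrees of its labels. Thus bar degree $0$ consists of the trivial tree, and bar degree $1$ consists of the one-vertex trees with a label of degree $0$. Each $\T(j)$ is $\Sigma_j$-free, so the following standard formalism applies in every characteristic; see \cite{Fr09} and \cite[Chapter 10]{LV}.

For a graded vector space $A$, put
\[
\T(A)=\bigoplus_{j\geq1}\T(j)\otimes_{\Sigma_j}A^{\otimes j}.
\]
A \emph{cochain} is a linear map $\varphi\colon\T(A)\to A$, and $\varphi_s$ denotes its restriction to bar degree $s$. Each cochain extends to a coderivation $D_\varphi$, which applies $\varphi$ to one terminal subtree (possibly a single leaf) in all possible ways. We write $\varphi\star\psi=\varphi D_\psi$. Bar degrees add under $\star$.

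A \emph{structure} on $A$ is a cochain $\alpha$ of cohomological degree $1$ with $(d_\T+D_\alpha)^2=0$. Its component $\alpha_0\colon A\to A$ is a differential. If $A$ is a graded-commutative algebra, it has a structure $\mu$ concentrated in bar degree $1$, which multiplies all inputs. Put
\[
\delta\varphi=\mu\star\varphi-(-1)^{|\varphi|}\varphi\,(d_\T+D_\mu).
\]
Then $\alpha=\mu+\alpha'$ is a structure if and only if
\begin{equation}\label{eq:MC}
\delta\alpha'+\alpha'\star\alpha'=0.
\end{equation}
A cochain $\gamma$ of degree $0$ determines a coalgebra endomorphism $\Phi_\gamma$ of $\T(A)$, whose projection to $A$ is the canonical projection plus $\gamma$. If $\Phi_\gamma$ is invertible, conjugating $d_\T+D_\alpha$ by it gives a new structure. The map $\id+\gamma_0$ is then an isomorphism between the underlying complexes.

All of this extends linearly to a commutative coefficient ring concentrated in even degrees. Signs follow the Koszul rule.

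\section{A small model for the equivariant cochains}\label{sec:model}

Fix $X$ as in \eqref{eq:exterior}. Since $G$ is a $p$-group, it acts unitriangularly on the indecomposables of $\HH^*(X)$ in each degree. We can therefore choose the generators so that $|y_1|\leq\dots\leq|y_k|$, and so that $gy_i-y_i$ lies in the subalgebra generated by $y_1,\dots,y_{i-1}$ for every $g\in G$.

Put $N=2^{k+2}$. On the algebra
\[
M=R\otimes\Lambda(y_1,\dots,y_k)
\]
we define a multiplicative grading $\Theta$, the \emph{fibre degree}, by $\Theta(R)=0$ and $\Theta(y_i)=N|y_i|+2^i$. Note that
\begin{equation}\label{eq:triangular}
\text{a monomial of fibre degree less than $\Theta(y_i)$ involves no $y_j$ with $j\geq i$.}
\end{equation}
The fibre degree of an element of $\T(M)$ is the sum of the fibre degrees of its inputs.

\begin{definition}
A cochain $\varphi$ has \emph{level $\geq\ell$} if it does not increase $\Theta$, and $\varphi_s$ decreases $\Theta$ by at least $(\ell-s)/2$ for every $s$. Its \emph{level $\ell$ part} is the sum of the components of the $\varphi_s$ which decrease $\Theta$ by exactly $(\ell-s)/2$.
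\end{definition}

Levels add under $\star$. The product $\mu$ has level $1$, and $\delta$ raises the level by $1$. An element of bar degree $s$ and fibre degree $\theta$ is killed by all cochains of level greater than $s+2\theta$. Hence sequences of cochains which converge with respect to the level are eventually constant on each element.

\begin{proposition}\label{prop:model}
There is a structure $\alpha=\mu+\alpha'$ on $M$, with $\alpha'$ of level $\geq2$, and an isomorphism $\HH^*(M,\alpha_0)\cong\HH^*_G(X)$ under which the inclusion $R\subset M$ induces the canonical map $R\to\HH^*_G(X)$.
\end{proposition}

\begin{proof}
Let $H_{\leq\theta}\subset\HH^*(X)$ be spanned by the monomials of fibre degree at most $\theta$. By the choice of generators, this is a $G$-stable multiplicative filtration. Its graded quotients have dimension at most one, and the associated graded algebra is $\Lambda(y_1,\dots,y_k)$ with trivial action.

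Let $D$ be the $\E$-algebra of normalized singular cochains of $X$. For $\theta=Nn+\theta'$ with $0\leq\theta'<N$, let $D_{\leq\theta}$ consist of all cochains of degree less than $n$, together with the cocycles of degree $n$ whose class lies in $H_{\leq\theta}$. This is a $G$-stable subcomplex with cohomology $H_{\leq\theta}$. Operations of $\E$ of positive homological degree lower the cohomological degree, and those of degree zero induce the cup product on cohomology. So every operation maps $D_{\leq\theta_1}\otimes\dots\otimes D_{\leq\theta_j}$ to $D_{\leq\theta_1+\dots+\theta_j}$.

It follows that $C=(C^*(EG)\otimes D)^G$ is a filtered $\E$-algebra. Its cohomology is $\HH^*_G(X)$, and $C_{\leq0}=C^*(BG)$. Each $\gr_\theta D$ has cohomology in at most one degree, with trivial action. Thus $\HH^*(\gr C)=M$ as an algebra graded by $\Theta$.

Choose a homogeneous contraction of $\gr C$ onto $M$. The filtration is exhaustive and bounded below, so the perturbation lemma gives a filtered contraction of $C$ onto $(M,\alpha_0)$, where $\alpha_0$ strictly decreases $\Theta$. In filtration $0$ the contraction is unchanged, which gives the assertion about $R$.

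Now apply the tree formula for homotopy transfer \cite[\S10.3]{LV}, which involves no denominators. It places the inclusion at the leaves of a tree, the homotopy on the inner edges and the projection at the root. The resulting structure $\alpha$ does not increase $\Theta$. The part of $\alpha_1$ which preserves $\Theta$ is the product of $\HH^*(\gr C)$, that is, $\mu$. Hence $\alpha-\mu$ has level $\geq 2$.
\end{proof}

\section{The bar complex and its equivariant splitting}\label{sec:bar}

Let $V$ be the span of $y_1,\dots,y_k$, and consider the free graded-commutative algebra
\[
A=\F[\xi_1,\dots,\xi_r]\otimes\Lambda(t_1,\dots,t_r)\otimes\Lambda(V),\qquad|\xi_i|=2.
\]
We make $A$ a Hopf algebra with primitive generators, with augmentation $\epsilon$ and antipode $\chi$. Since all of $V$ is odd, the algebraic group $\GL(V)$ acts on $A$ and on $\T(A)$, provided degrees are only remembered modulo $2$.

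\subsection{Symbols}
Write $\Delta a=\sum a'\otimes a''$. The \emph{symbol} of a cochain $\varphi$ is
\[
\widehat\varphi(T;a_1,\dots,a_j)=\sum\pm\,\chi(a_1'\cdots a_j')\,\varphi(T;a_1'',\dots,a_j'').
\]
Omitting $\chi$ gives the inverse transformation, so a cochain can be prescribed by its symbol. A derivation of $A$, regarded as a cochain of bar degree $0$, has a symbol supported on the generators, where it agrees with the derivation.

The cochain $\mu\star\varphi$ is a sum of terms $\pm\varphi(T';a_I)\prod_{i\notin I}a_i$, where $T'$ is a subtree attached to the root and $I$ is its set of leaves. Replacing each factor $a_i$ with $i\notin I$ by $\epsilon(a_i)$, we obtain the differential for cochains with values in the $A$-module $\F$. Let $B$ be the corresponding chain complex. So $B=\T(A)$, with the differential $\partial$ for which $\delta\varphi=-(-1)^{|\varphi|}\varphi\,\partial$ on $\F$-valued cochains. It lowers the bar degree by one.

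\begin{lemma}\label{lem:symbol}
For every cochain $\varphi$ we have $\widehat{\delta\varphi}=-(-1)^{|\varphi|}\,\widehat\varphi\,\partial$.
\end{lemma}

\begin{proof}
As $\Delta$ is multiplicative, taking symbols commutes with precomposition by $d_\T+D_\mu$. As $\sum\chi(a')a''=\epsilon(a)$, the symbol of a term $\varphi(T';a_I)\prod_{i\notin I}a_i$ is $\widehat\varphi(T';a_I)\prod_{i\notin I}\epsilon(a_i)$.
\end{proof}

The differential $\partial$ is $\GL(V)$-equivariant and preserves the total number of $\xi$'s, of $t$'s and of $y$'s among the inputs. We refer to these as \emph{letters}, and we decompose $B$ according to the three numbers. For a summand with $a$ even and $b$ odd letters we write
\[
n=a+b,\qquad \nu=2a+b.
\]

\subsection{The vanishing line}
The next statement is a consequence of Cartan's computations. For polynomial algebras, compare Richter--Robinson \cite{RR}. The idea of exploiting a sloped vanishing line for $E_\infty$-homology is familiar from the work of Galatius, Kupers and Randal-Williams \cite{GKRW}.

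\begin{proposition}\label{prop:line}
The homology of $B$ is the sum of the span of the generators of $A$, in bar degree $0$, and of classes with $n\geq p$ and $s\geq\nu-2$.
\end{proposition}

\begin{proof}
The $\F$-valued cochains are the derivations from the bar--cobar resolution of the $\E$-algebra $A$ to $\F$. So $B$ computes the $E_\infty$ Andr\'e--Quillen homology, with coefficients in $\F$, of the algebra obtained by adjoining a new unit to $A$. That algebra is $\F\times A$, and its projection to $A$ is the localization at an idempotent, which has trivial cotangent complex. Therefore $B$ computes the $E_\infty$-homology of the augmented algebra $A$.

By \cite{Fr11} (see also \cite{BM}), this homology is the colimit, along the suspension maps, of the reduced homology of the $m$-fold bar constructions of $A$, shifted down by $m$. Suspension kills products. It therefore suffices to consider algebra generators, and we can treat one generator $v$ of $A$ at a time. Put $\nu_0=1$ if $v$ is odd and $\nu_0=2$ if $v$ is even.

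By \cite{Cartan}, the iterated bar constructions are computed by repeating the rules
\[
\F[u]\rightsquigarrow\Lambda(\sigma u),\qquad
\Lambda(u)\rightsquigarrow\Gamma(\sigma u),\qquad
\F[u]/(u^p)\rightsquigarrow\Lambda(\sigma u)\otimes\Gamma(\phi u),
\]
where $\Gamma(u)$ is the tensor product of the truncated algebras on the iterated divided powers $\gamma_p^i u$. The effect of the three operations on $(s,\nu)$ is
\[
\sigma\colon(s+1,\nu),\qquad\gamma_p\colon(ps,p\nu),\qquad\phi\colon(ps+2,p\nu).
\]
The operations $\sigma$ and $\phi$ pass from $m$ to $m+1$, while $\gamma_p$ keeps $m$. Both $\gamma_p$ and $\phi$ are only applied when $m\geq\nu_0$.

We claim that $q=s-\nu+\nu_0$ satisfies $q\geq m$ for every generator. This holds for $v$, and $\sigma$ increases $q$ by one. If $q\geq m\geq\nu_0$, then $\gamma_p$ replaces $q$ by $p(q-\nu_0)+\nu_0\geq q$, and $\phi$ replaces it by $p(q-\nu_0)+\nu_0+2\geq q+1$. This proves the claim, so the stable degree $s-m$ is at least $\nu-2$. Finally, every generator other than $\sigma^mv$ has at least $p$ letters.
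\end{proof}

\subsection{The equivariant contraction}
We use two facts about polynomial representations of $\GL_k$ which are homogeneous of degree $e$, that is, modules over the Schur algebra $S(k,e)$.
\begin{itemize}
\item[(S1)] Tensor products of exterior powers of $V$ are tilting modules, so all higher $\Ext$ groups between them vanish \cite{Donkin}.
\item[(S2)] If $p>k$, the global dimension of $S(k,e)$ is $2(k-1)\lfloor e/p\rfloor$, by Parker \cite{Parker}. In particular, $S(k,e)$ is semisimple for $e<p$.
\end{itemize}

\begin{definition}\label{def:low}
A summand of $B$ with given numbers of letters and given bar degree $s$ is \emph{low} if
\[
n<p\qquad\text{or}\qquad s\leq\nu-3-2(k-1)\lfloor n/p\rfloor,
\]
and \emph{high} otherwise.
\end{definition}

Let $\pi$ be the projection of $B$ onto the summands with $n=1$ and $s=0$, which form the span of the generators.

\begin{proposition}\label{prop:split}
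Assume $p>k$. There is a $\GL(V)$-equivariant map $h$ from the low part of $B$ to $B$, which preserves the numbers of letters and raises the bar degree by one, such that on the low part
\[
\partial h+h\partial=\id-\pi,\qquad (h\partial)^2=h\partial.
\]
\end{proposition}

\begin{proof}
Fix the numbers of letters, and let $Z_s\subset B_s$ be the cycles in this summand. If $n<p$, the complex splits equivariantly by (S2), and its homology is the image of $\pi$ by Proposition~\ref{prop:line}.

Let $n\geq p$, and put $g=2(k-1)\lfloor n/p\rfloor$. Since each $\T(j)$ is $\Sigma_j$-free, each $B_s$ is a direct sum of tensor products of exterior powers of $V$. They all have the same polynomial degree, which is at most $n$. By Proposition~\ref{prop:line}, the sequences
\begin{equation}\label{eq:cycles}
0\to Z_{s+1}\to B_{s+1}\to Z_s\to0
\end{equation}
are exact for $s\leq\nu-3$. We show by induction that they split for $s\leq\nu-3-g$. We know that $Z_s$ is a direct summand of $B_s$, either because $Z_0=B_0$ or by the previous step. By (S1), $\Ext^i(Z_s,B_j)=0$ for all $i>0$ and all $j$; infinite direct sums cause no problem, as the Schur algebra is finite-dimensional. Dimension shifting along \eqref{eq:cycles} and (S2) now give
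\[
\Ext^1(Z_s,Z_{s+1})\cong\Ext^{g+1}(Z_s,Z_{s+1+g})=0.
\]

In both cases, we obtain equivariant complements $C_{s+1}$ of $Z_{s+1}$ in $B_{s+1}$ for all low $s$, and we put $C_0=0$. Define $h$ on $B_s$ to be the inverse of $\partial|_{C_{s+1}}$ on the boundaries, and zero on $C_s$ and on the image of $\pi$. Then $h\partial$ is the projection onto $C_s$, and both identities follow.
\end{proof}

Equivariance has the following consequence, which we use repeatedly. Let $K$ be an extension field of $\F$. Grade $K\otimes A$ multiplicatively by assigning one real number to all $\xi_i$, one to all $t_i$, and arbitrary real numbers to the vectors of \emph{any} basis of $K\otimes V$. Then $h$ preserves this grading, because it commutes with the maximal torus of that basis. The Hopf algebra structure is homogeneous as well. Hence a cochain raises such a grading by a given amount if and only if its symbol does. In particular, $h$ and the passage to symbols respect the internal degree and the fibre degree.

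For a cochain $\varphi$, we define two new cochains by their symbols:
\[
\widehat{H\varphi}=\begin{cases}\widehat\varphi\,h&\text{on the low part,}\\0&\text{on the high part,}\end{cases}
\qquad
\widehat{\varphi^{\hi}}=\begin{cases}0&\text{on the low part,}\\\widehat\varphi&\text{on the high part.}\end{cases}
\]
Note that $(H\varphi)_s$ depends only on $\varphi_{s+1}$, so $H$ lowers the level by one.

\section{The normal form and the $k$ equations}\label{sec:normal}

From now on we assume $p>2k(2k+1)$. Let $P=\F[\lambda_1,\dots,\lambda_r]$ with $|\lambda_i|=2$ and $\Theta(\lambda_i)=0$. The substitution
\[
x_i=\lambda_i+\xi_i
\]
identifies the $P$-algebras $P\otimes M$ and $P\otimes A$. So the structure of Proposition~\ref{prop:model} extends to a $P$-linear structure on $P\otimes A$, which we think of as its expansion around the variable point $\lambda$. We now normalize it, following Kuranishi's method in deformation theory.

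\begin{proposition}\label{prop:normal}
There is a $P$-linear structure $\alpha=\mu+\alpha'$ on $P\otimes A$, with $\alpha'$ of level $\geq2$, such that
\begin{enumerate}
\item $\widehat{\alpha'}\,h\partial=0$ on the low part of $B$, and
\item the complex $(P\otimes A,\alpha_0)$ is isomorphic to $P\otimes M$, with the differential of Proposition~\ref{prop:model}, by a $P$-linear map which is the identity on $P\otimes R$.
\end{enumerate}
\end{proposition}

\begin{proof}
We start from the extended structure. Suppose that (1) holds for the parts of $\alpha'$ of level less than $\ell$, where $\ell\geq2$, and let $\psi$ be the level $\ell$ part. Define a cochain $\gamma$ by $\widehat\gamma=-\widehat\psi\,h$ on those summands in bar degree $s-1$ for which the summand with the same letters in bar degree $s$ is low, and by $\widehat\gamma=0$ elsewhere. Then $\gamma$ has degree $0$ and level $\ell-1\geq1$, so $\Phi_\gamma$ is invertible.

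Conjugation by $\Phi_\gamma$ replaces $\alpha$ by $\alpha-\delta\gamma$, up to terms of level greater than $\ell$. Indeed, each remaining term involves $\gamma$ together with $\alpha'$, and so has level $\geq\ell+1$, or involves $\gamma$ at least twice together with $\mu$, and so has level $\geq2\ell-1\geq \ell+1$. By Lemma~\ref{lem:symbol}, the new level $\ell$ part has symbol $\widehat\psi\,(\id-h\partial)$ on the low part. It satisfies (1) because $h\partial$ is idempotent.

The successive conjugations converge with respect to the level. Each $\gamma_0$ strictly decreases $\Theta$, so $\id+\gamma_0$ is the identity in fibre degree $0$. This gives (2).
\end{proof}

Fix such a structure. Let $Q$ be the $P$-linear derivation of $P\otimes A$ which agrees with $\alpha_0$ on the generators, and put
\[
\beta=\alpha'-Q.
\]
Since $\alpha_0$ strictly decreases $\Theta$, it vanishes on $1$, on the $\xi_i$ and on the $t_i$. By \eqref{eq:triangular}, $Q(y_i)$ involves no $y_j$ with $j\geq i$. Both $Q$ and $\beta$ have level $\geq2$.

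\begin{corollary}\label{cor:recursion}
We have
\begin{equation}\label{eq:recursion}
\beta=(\alpha')^{\hi}-H\bigl(Q\star\beta+\beta\star Q+\beta\star\beta\bigr).
\end{equation}
\end{corollary}

\begin{proof}
As $\alpha_0(1)=0$, we have $\widehat Q=\widehat{\alpha'}\pi$. So \eqref{eq:recursion} holds on the high part. On the low part, Propositions~\ref{prop:split} and \ref{prop:normal}, Lemma~\ref{lem:symbol} and equation \eqref{eq:MC} give
\[
\widehat\beta=\widehat{\alpha'}\,\partial h=\widehat{\delta\alpha'}\,h=-\widehat{\alpha'\star\alpha'}\,h.
\]
Finally, $H(Q\star Q)=0$, since $Q\star Q$ is concentrated in bar degree $0$.
\end{proof}

\begin{definition}\label{def:f}
For $i=1,\dots,k$, let $f_i=\epsilon(\alpha_0(y_i))\in P$ be the constant term of $\alpha_0(y_i)$ with respect to $\xi$, $t$ and $y$. It is homogeneous of degree $|y_i|+1>0$.
\end{definition}

\section{Weights at a common zero}\label{sec:weights}

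Let $K$ be an algebraic closure of $\F$, and let $c\in K^r$ be a common zero of $f_1,\dots,f_k$. Specializing $\lambda$ to $c$ gives a $\Z/2$-graded structure on $A_K=K\otimes A$. We keep the names $\alpha$, $\alpha'$, $Q$ and $\beta$ for the specialized cochains. They still satisfy \eqref{eq:recursion}, and now no $Q(y_i)$ has a constant term. Our goal is to show that no boundary has one.

The assumption on $p$ allows us to fix a real number $\eta$ with
\begin{equation}\label{eq:eta}
\frac{2k+1}{p}<\eta<\frac1{2k}.
\end{equation}

\subsection{Weightings and the higher operations}

\begin{definition}
A \emph{weighting} consists of vectors $u_i\in y_i+\langle y_1,\dots,y_{i-1}\rangle_K$ and integers $1\leq w_i\leq k+1$, for $i=1,\dots,k$. It defines a multiplicative grading $\omega$ of $A_K$, the \emph{weight}, by
\[
\omega(\xi_j)=2-\eta,\qquad\omega(t_j)=1-\eta,\qquad\omega(u_i)=1-\eta w_i.
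\]
\end{definition}

By \eqref{eq:eta}, all generators have positive weight. The subspace $A_{<\theta}\subset A_K$ of elements of fibre degree less than $\theta$ is spanned by monomials in the $\xi_j$, $t_j$ and $u_i$, so it is graded by weight.

Let $\varphi$ be a cochain which does not increase $\Theta$. We say that $\varphi$ \emph{gains $d$ below $\theta$} if, on inputs of total fibre degree less than $\theta$, each $\varphi_s$ raises the weight by at least $d-s$. It does so \emph{strictly} if each $\varphi_s$ raises the weight by more than $d-s$. We allow $\theta=\infty$. The following two rules hold below any fixed $\theta$:
\begin{itemize}
\item if $\varphi$ and $\psi$ gain $1$, and one of them does so strictly, then $\varphi\star\psi$ strictly gains $2$;
\item if $\varphi$ strictly gains $2$, then $H\varphi$ strictly gains $1$.
\end{itemize}
The second rule uses that $h$ preserves both $\Theta$ and $\omega$.

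\begin{lemma}\label{lem:gain}
Fix a weighting and a bound $\theta$. If $Q$ gains $1$ below $\theta$, then $\beta$ strictly gains $1$ below $\theta$.
\end{lemma}

\begin{proof}
We first show that $(\alpha')^{\hi}$ strictly gains $1$, whatever the weighting. An element of a high summand has weight at most $\nu-\eta n$, and it satisfies
\[
n\geq p,\qquad s\geq\nu-2-2(k-1)n/p.
\]
Its image under any symbol has non-negative weight. So the change in weight is at least
\[
\eta n-\nu\ \geq\ \eta n-2-2(k-1)\frac np-s\ >\ 3\,\frac np-2-s\ \geq\ 1-s,
\]
where we used $\eta>(2k+1)/p$.

Now consider the operator
\[
\Psi(\varphi)=(\alpha')^{\hi}-H(Q\star\varphi+\varphi\star Q+\varphi\star\varphi)
\]
on cochains of level $\geq2$. If $\varphi-\varphi'$ has level $\geq\ell$, then $\Psi(\varphi)-\Psi(\varphi')$ has level $\geq\ell+1$. By \eqref{eq:recursion}, $\beta$ is a fixed point of $\Psi$, so the iterates $\Psi^m(0)$ converge to $\beta$. By the two rules above, each iterate strictly gains $1$ below $\theta$. The sequence is eventually constant on each element, so the same holds for $\beta$.
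\end{proof}

\subsection{Construction of the weights}
It remains to find a weighting for which $Q$ raises the weight by at least $1$. The obvious recursive choice would allow the $w_i$ to double at each step. To keep them linear in $k$, we use the familiar fact that the lower central series of a nilpotent Lie algebra has no gaps, in the following form.

\begin{lemma}\label{lem:cocycle}
Let $U=\bigoplus_{w\geq1}U_w$ be a finite-dimensional vector space of odd elements with an auxiliary grading $w$. Let $d$ be an odd derivation of $\Lambda(U)$ which maps $U$ to $\Lambda^2U$, preserves $w$, and is injective on $U_w$ for all $w\geq2$. If $z\in\Lambda^2U$ is nonzero and homogeneous of degree $w$, and $dz=0$, then $U_{w-1}\neq0$.
\end{lemma}

\begin{proof}
Dualizing $d$ gives an alternating bracket on $U^*$. By injectivity, $U^*$ is generated by $U_1^*$ under this bracket. Regard $z$ as an alternating form on $U^*$. The condition $dz=0$ reads
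\[
z([a,b],e)+z([b,e],a)+z([e,a],b)=0,
\]
so the radical of $z$ is closed under the bracket. If $U_{w-1}=0$, the radical contains $U_1^*$ by homogeneity, and then $z=0$.
\end{proof}

\begin{proposition}\label{prop:weights}
There is a weighting for which $\alpha_0$ raises the weight by at least $1$ on all of $A_K$. In particular, $\epsilon\circ\alpha_0=0$.
\end{proposition}

\begin{proof}
Give the $t_j$ the auxiliary degree $w=1$, and put $dt_j=0$. By induction on $i$, we construct $u_i$, its auxiliary degree $w_i$, and a homogeneous element $du_i$ of degree $w_i$. The element $du_i$ is quadratic in the $t_j$ and $u_1,\dots,u_{i-1}$, and we require:
\begin{enumerate}
\item $w_i\leq i+1$;
\item $Q(u_i)$ has weight at least $\omega(u_i)+1=2-\eta w_i$, and modulo $(\xi_1,\dots,\xi_r)$ its component of exactly this weight is $du_i$;
\item on the span of the $t_j$ and $u_1,\dots,u_i$, the map $d$ is injective in auxiliary degrees $\geq2$.
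\end{enumerate}

Suppose this has been done for the indices less than $i$. Let $U$ be the span of the $t_j$ and $u_1,\dots,u_{i-1}$; its auxiliary degrees are at most $i\leq k$. Complete the data provisionally to a weighting, by taking $u_j=y_j$ and $w_j=1$ for $j\geq i$. Put $\theta=\Theta(y_i)$. By \eqref{eq:triangular} and (2), the derivation $Q$ gains $1$ below $\theta$. Lemma~\ref{lem:gain} therefore gives
\begin{equation}\label{eq:leading}
\alpha_0=Q+(\text{terms raising the weight by more than }1)\quad\text{on }A_{<\theta}.
\end{equation}

Let $u\in y_i+\langle y_1,\dots,y_{i-1}\rangle_K$. The element $Q(u)=\alpha_0(u)$ is even, lies in $A_{<\theta}$, and has no constant term. So we can write
\[
Q(u)=q_2(u)+q'(u),\qquad q_2(u)\in\Lambda^2U,
\]
where each monomial of $q'(u)$ contains some $\xi_j$ or at least four odd generators from $U$. Monomials of the first kind have weight at least $2-\eta$. Those of the second kind have weight at least $4(1-\eta k)>2$.

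Let $w(u)$ be the largest auxiliary degree occurring in $q_2(u)$, with $w(u)=1$ if $q_2(u)=0$. Choose $u_i$ so that $w_i=w(u_i)$ is minimal, and let $du_i$ be the component of $q_2(u_i)$ of degree $w_i$. A quadratic monomial of auxiliary degree $w$ has weight $2-\eta w$, so (2) holds.

If $w_i=1$, then (1) and (3) are clear. Suppose that $w_i\geq2$. If $du_i$ were equal to $dv$ for some $v\in U_{w_i}$, then $v$ would be a combination of $u_1,\dots,u_{i-1}$, and $w(u_i-v)<w_i$ would contradict minimality. This proves (3).

For (1), note that $2-\eta w_i<2-\eta$, so $du_i$ is the entire component of lowest weight of $Q(u_i)$. Consider the equation
\[
\alpha_0(Q(u_i))=\alpha_0^2(u_i)=0
\]
in weight $3-\eta w_i$ and modulo the $\xi_j$. By \eqref{eq:leading}, and by (2) for the smaller indices, it says that $d(du_i)=0$. Lemma~\ref{lem:cocycle} gives $U_{w_i-1}\neq0$, and hence $w_i\leq i+1$. This completes the induction.

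For the final weighting, $Q$ raises the weight of every generator by at least $1$, so it gains $1$ below $\infty$. By Lemma~\ref{lem:gain}, $\alpha_0=Q+\beta_0$ raises the weight by at least $1$. All weights are non-negative and the constants have weight $0$, so $\epsilon\circ\alpha_0=0$.
\end{proof}

\subsection{Proofs of the main results}

\begin{proof}[Proof of Theorem~\ref{thm:height}]
Let $g\in I_X$. By Proposition~\ref{prop:model}, $g(x)$ is a boundary in $M$. By Proposition~\ref{prop:normal}(2), $g(\lambda+\xi)$ is a boundary in $P\otimes A$. If $c\in K^r$ is a common zero of $f_1,\dots,f_k$, then $g(c+\xi)$ is a boundary in $A_K$, and Proposition~\ref{prop:weights} gives
\[
g(c)=\epsilon\bigl(g(c+\xi)\bigr)=0.
\]
Thus the zero set of $I_X$ contains the zero set of $f_1,\dots,f_k$. The latter contains the origin, so by Krull's theorem it has dimension at least $r-k$. Hence $I_X$ has height at most $k$.
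\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:rank}]
Identify $\F[x_1,\dots,x_r]$ with the ring of polynomial functions on $G\otimes K=K^r$ which are defined over $\F$. Let $W\subset K^r$ be the union of the finitely many subspaces $G_z\otimes K$, for $z\in X$.

A polynomial $g$ vanishing on $W$ restricts to zero in the cohomology of every isotropy group. It therefore annihilates the equivariant cohomology of each pair of consecutive skeleta of $X$, and so $g^{\dim X+1}\in I_X$. It follows that the zero set of $I_X$ is contained in $W$. By Theorem~\ref{thm:height}, one of the subspaces $G_z\otimes K$ has dimension at least $r-k$.

Finally, suppose that $G$ acts freely and continuously on a closed manifold $X$ satisfying \eqref{eq:exterior}. Then $\HH^*_G(X)=\HH^*(X/G)$ vanishes in large degrees. So $I_X$ has height $r$, and Theorem~\ref{thm:height} gives $r\leq k$.
\end{proof}

\section{Discussion of the remaining cases}\label{sec:discussion}

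We close by locating the places where the hypotheses were used. Nothing in this section is needed for the proofs.

\subsection{The size of the prime}
The bound $p>2k(2k+1)$ is the condition for a number $\eta$ as in \eqref{eq:eta} to exist, and the two inequalities there have different origins.

The upper bound on $\eta$ reflects the nilpotency class of the quadratic part of $Q$, which can be of the order of $k$. The lower bound has two contributions. A constant comes from the vanishing line itself, and the term $2(k-1)$ is the price of making the contraction equivariant. If this price could be avoided, one would expect a threshold linear in $k$.

Going below a linear threshold seems to require a different idea. The Massey product $\langle t_i,\dots,t_i\rangle=\pm x_i$ has a nonzero constant term at a typical point $c$, and it is only negligible for our weights when $\eta>2/p$. At the same time, the weight of an iterated bracket of length $w$ is at most $1-\eta w$, and this has to stay positive.

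\subsection{Even-dimensional spheres}
An even-dimensional sphere would contribute a second kind of polynomial generator to $A$. Unlike the $\xi_i$, such a generator need not be closed, and its differential may have a linear term. This is incompatible with giving even generators weight close to $2$ and odd generators weight close to $1$. Moreover, the symmetric powers of these generators are not tilting modules in general, so the proof of Proposition~\ref{prop:split} would have to be changed. Hanke's theorem \cite{Hanke} shows that for very large primes only the odd-dimensional spheres contribute to the free rank, and we expect this to hold under a polynomial bound in $k$ as well.

\end{document}
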